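\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Sign changes in the sphere problem]{On the number of sign changes of the error term in the sphere problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P(x)$ be the number of lattice points in the three-dimensional ball of radius $\sqrt x$, minus its volume. We prove that the number $V(X)$ of sign changes of $P$ in $[0,X]$ satisfies
$$
V(X)\sim\Big(\frac{21\zeta(3)}{\pi}\Big)^{1/2}\frac{X}{\sqrt{\log X}} .
$$
The classical lower bound is of order $X^{1/2}$. The formula comes from a Gaussian local limit theorem for $P(n)/\sqrt n$. Both results are unconditional.
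\end{abstract}

\maketitle

\section{Introduction and statement of results}

The error term in the sphere problem is
$$
P(x):=\sum_{0\le n\le x}r(n)-\frac{4\pi}3x^{3/2},
$$
where $r(n)$ counts the representations of $n$ as a sum of three squares. (See Bellotti and Kerr \cite{BK} for the latest upper bounds and their history.) By a theorem of Jarn\'{\i}k \cite{J}, with the constant as evaluated by Bleher and Dyson \cite{BD},
\begin{equation}\label{jarnik}
\int_0^XP(x)^2\,dx\sim2\pi^2\sigma^2X^2\log X,\qquad \sigma^2:=\frac{2}{21\zeta(3)} .
\end{equation}

This paper concerns the number $V(X)$ of sign changes of $P$ in $[0,X]$. Steinig's general theorem \cite{St} on arithmetical error terms gives $V(X)\gg X^{1/2}$. Since $P$ decreases between integers, $V(X)\ll X$. We know of no improvement in the order of either bound. We shall find $V(X)$ asymptotically.

\begin{thm}\label{t1}
As $X\to\infty$,
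$$
V(X)\sim\Big(\frac{21\zeta(3)}{\pi}\Big)^{1/2}\frac{X}{\sqrt{\log X}} .
$$
\end{thm}

The constant is $2.83\ldots$. The typical size of $P(n)/\sqrt n$ is $\sqrt{\log n}$, whereas $P$ can cross zero between $n$ and $n+1$ only if $P(n)/\sqrt n$ is bounded. We therefore need the distribution of this quantity in intervals of fixed length.

\begin{thm}\label{t2}
Fix $\ell>0$. As $X\to\infty$ we have, uniformly for real $u$,
\begin{multline*}
\#\Big\{X\le n<2X:\ u<\frac{P(n)}{2\pi\sqrt n}\le u+\ell\Big\}\\
=\frac{\ell X}{\sqrt{2\pi\sigma^2\log X}}\Big(\exp\Big(-\frac{u^2}{2\sigma^2\log X}\Big)+o(1)\Big).
\end{multline*}
\end{thm}

It follows that the numbers $P(n)/\sqrt n$ are dense in $\R$, that $P(x)/\sqrt{x\log x}$ has a Gaussian limit law, and that $P$ takes each sign half of the time. The Gaussian law alone would say only that $V(X)=o(X)$. It is one step of our argument, and as we have not found it in the literature we prove it in Lemma~\ref{clt}. The closest earlier work is that of Heath-Brown \cite{HB} on the limit law in the circle problem, of Bleher and Bourgain \cite{BB} on shifted balls, and of Chamizo \cite{Ch} on lower bounds for the moments of $P$. The use of value distribution to detect sign changes goes back to Selberg's work \cite{Se} on the argument of $\zeta(\frac12+it)$.

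We also need a spacing estimate. For $\alpha\in\{-1,\frac12\}$ and $N,K\ge1$, let $\mathcal N(N,K)$ count the integers $n_1,\dots,n_4\in[N,16N]$ with
$$
|n_1^\alpha-n_2^\alpha-n_3^\alpha+n_4^\alpha|\le c_0N^{\alpha-2},\qquad
0<\Big|\log\frac{n_1}{n_2}\Big|,\ \Big|\log\frac{n_3}{n_4}\Big|\le\frac8K ,
$$
where $c_0$ is a small absolute constant.

\begin{thm}\label{t3}
We have $\mathcal N(N,K)\ll K^{-1/6}N^2\log2N$. Moreover $\mathcal N(N,1)=o(N^2\log N)$ as $N\to\infty$.
\end{thm}

Robert and Sargos \cite{RS} obtained the bound $N^{2+\e}$, which is too weak for our purpose. Like them and Huang \cite{Hu}, we exploit the duality given by Poisson summation. The gain from $O$ to $o$ comes from an equidistribution theorem of P.~Yang \cite{Y}, which rests on Ratner's theorem and gives no rate. Ratner's theorem was applied to the spacing of square roots by Elkies and McMullen \cite{EM}.

\section{Lemmas for the proof of Theorems \ref{t1} and \ref{t2}}

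In this section and the next we assume Theorem~\ref{t3}, which is proved independently in Sections 4 and 5. Put $e(x)=e^{2\pi ix}$ and $L=\log X$. The symbols $\E$ and $\PP$ refer to a uniformly distributed $x\in[X,2X)$. Let
$$
\tilde r(n)=\frac{r(n)}{2\pi\sqrt n},\qquad F(x)=\frac{P(n)}{2\pi\sqrt n}\quad(n\le x<n+1).
$$
For $\xi=a/q$ in lowest terms set
$$
g(\xi)=\Big(\frac1q\sum_{m\bmod q}e(-\xi m^2)\Big)^3,\qquad c(\xi)=\frac{g(\xi)}{2\pi i\xi}\quad(\xi\ne0).
$$
Then $|g(\xi)|^2=\vartheta_qq^{-3}$, where $\vartheta_q=1,0,8$ according as $2\nmid q$, $2\,\|\,q$, $4\mid q$. Hence
\begin{equation}\label{cbound}
|c(\xi)|^2\ll\frac1{qa^2},\qquad\sum_{\lambda/2<\xi\le\lambda}|c(\xi)|^2\ll1\quad(\lambda>0).
\end{equation}
Finally, define
$$
\mathfrak S_Q(n)=\sum_{q\le Q,\ 0\le\xi<1}g(\xi)e(\xi n),\qquad
A_Q(x)=\sum_{2\le q\le Q,\ |\xi|\le Q}c(\xi)e(\xi x).
$$

\begin{lem}\label{approx}
Let $2\le Q\le X^{1/10}$ and $0\le y\le Q$. Then
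\begin{gather}
\sum_{X\le n<2X}|\tilde r(n)-\mathfrak S_Q(n)|^2\ll X/Q,\label{sing}\\
\E\,|(F-A_Q)(x+y)-(F-A_Q)(x)|^2\ll(1+y)^2Q^{-1}\log^2Q .\label{incr}
\end{gather}
\end{lem}

\begin{proof}
By a theorem of M\"uller (see \cite{CKO}),
$$
\sum_{n\le x}r(n)^2=\frac{8\pi^4}{21\zeta(3)}x^2+O(x^{14/9}).
$$
So the mean of $\tilde r(n)^2$ on $[X,2X)$ is $2\pi^2\sigma^2+O(X^{-4/9})$. An Euler product calculation gives $\sum_{0\le\xi<1}|g(\xi)|^2=2\pi^2\sigma^2$, and the terms with $q>Q$ contribute $O(1/Q)$ to this sum. Counting lattice points in residue classes modulo $q$ shows that the mean of $\tilde r(n)e(-\xi n)$ is $g(\xi)+O(qX^{-1/2})$. On expanding the square we find that the mean of $|\tilde r-\mathfrak S_Q|^2$ is $\ll Q^{-1}+Q^3X^{-1/2}+Q^6X^{-1}$. This is \eqref{sing}.

Since $P(x)\ll x$, we have $F(n)-F(n-1)=\tilde r(n)-1+O(n^{-1/2})$. Up to a constant, the periodic function $\sum_{n\le x}(\mathfrak S_Q(n)-1)$ has Fourier series $\sum_{2\le q\le Q}c(\xi)e(\xi x)$. For each $q$ the terms with $|\xi|>Q$ have $L^2$ norm $O(q^{-1}Q^{-1/2})$. Now \eqref{incr} follows from \eqref{sing} and the triangle inequality.
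\end{proof}

The next lemma is a form of Lindeberg's replacement argument. Fix a Schwartz function $w\ge0$, positive on $[0,1]$, with $\int w=1$ and with $\widehat w$ supported in $[-1,1]$. Given $x_0$ and $T$, write
$$
\langle\Phi\rangle=\int\Phi(x_0+Tx)w(x)\,dx .
$$
For $\Phi\ge0$, the mean of $\Phi$ on $[x_0,x_0+T]$ is $O(\langle\Phi\rangle)$.

\begin{lem}\label{lind}
Let $n\ge1$, let $\Xi\subset[1/Y,2^n/Y]$, and suppose that $\Xi\cup\{0\}$ is $8/T$-separated. Let
$$
f(x)=2\operatorname{Re}\sum_{\xi\in\Xi}c_\xi e(\xi x),\qquad v=2\sum_{\xi\in\Xi}|c_\xi|^2,
$$
where $\sum_{\lambda/2<\xi\le\lambda}|c_\xi|^2\ll1$ for all $\lambda$. Let $\mathcal E(\lambda,K)$ be the sum of $|c_{\xi_1}c_{\xi_2}c_{\xi_3}c_{\xi_4}|$ over the $\xi_j\in\Xi\cap(\lambda/4,\lambda]$ with
$$
|\xi_1-\xi_2-\xi_3+\xi_4|\le1/T,\qquad0<|\xi_1-\xi_2|,\ |\xi_3-\xi_4|\le\lambda/K .
$$
Suppose that $\kappa\ge1$ and that $\mathcal E(\lambda,K)\le\kappa K^{-1/20}$ for all $\lambda>0$, $K\ge1$. Then for $|t|\le1$,
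\begin{gather}
\langle e^{itf}\rangle=e^{-t^2v/2}+O(|t|^3n\sqrt\kappa),\label{l1}\\
\Big\langle\Big|\frac1Y\int_0^Ye^{itf(x+y)}dy-e^{-t^2v/2}\Big|^2\Big\rangle\ll|t|^3n\sqrt\kappa+t^2\sqrt n .\label{l2}
\end{gather}
\end{lem}

\begin{proof}
Norms are taken with respect to $\langle\cdot\rangle$, for which the exponentials $e(\pm\xi x)$ are orthonormal. A sum over $\xi\in(\lambda/4,\lambda]$ with coefficients $O(|c_\xi|)$ has fourth moment $\ll1+\mathcal E(\lambda,1)\ll\kappa$.

Fix $\lambda\ge8/T$. Let $D$ be the part of $f$ with $\lambda/2<\xi\le\lambda$, let $f_0$ be the part with $\xi\le\lambda/2$, and put $\Theta=e^{itf_0}$ and $d=\langle D^2\rangle$. We claim that
\begin{equation}\label{step}
\langle\Theta e^{itD}\rangle=e^{-t^2d/2}\langle\Theta\rangle+O(|t|^3\sqrt\kappa).
\end{equation}
Applying this to successive dyadic ranges, from the top down, gives \eqref{l1}.

Let $\delta_y(x)=f_0(x-y)-f_0(x)$. Summing over dyadic ranges, we have
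\begin{equation}\label{delta}
\|\delta_y\|_4\ll\lambda|y|\kappa^{1/4},\qquad\|\delta_y\|_2^2\ll\log(2+\lambda|y|).
\end{equation}
Take an even kernel $\psi(y)=\lambda\psi_1(\lambda y)$, with $\psi_1$ a fixed Schwartz function, such that $\widehat\psi(\eta)=1$ for $3\lambda/8\le|\eta|\le9\lambda/8$ and $\widehat\psi$ is supported in $\lambda/4<|\eta|<2\lambda$. Then $\langle\Theta D\rangle=\langle(\psi*\Theta)D\rangle$. As $\int\psi=0$,
$$
\psi*\Theta=it\Theta D'+O\Big(t^2\int|\psi(y)|\,\delta_y^2\,dy\Big),\qquad D':=\psi*f_0 .
$$
The polynomial $D'$ involves only $\xi\in(\lambda/4,\lambda/2]$. Using \eqref{delta}, Taylor's formula and $\langle|D|^3\rangle\le\|D\|_2\|D\|_4^2\ll\sqrt\kappa$, we obtain
$$
\langle\Theta e^{itD}\rangle=(1-\tfrac12t^2d)\langle\Theta\rangle-t^2\langle\Theta\Phi\rangle+O(|t|^3\sqrt\kappa),\qquad\Phi=\tfrac12(D^2-d)+DD' .
$$
All frequencies of $\Phi$ have size at least $8/T$. Write $\Phi=\sum_{m\ge0}\Phi_m$, where $\Phi_0$ has the frequencies of size $>\lambda/2$ and $\Phi_m$ those of size in $(2^{-m-1}\lambda,2^{-m}\lambda]$. By hypothesis $\|\Phi_m\|_2^2\ll\kappa2^{-m/20}$. We do not alter $\langle\Theta\Phi_m\rangle$ by subtracting from $\Theta$ its convolution with $\mu w(\mu\,\cdot)$, where $\mu=2^{-m-2}\lambda$. By \eqref{delta} the difference has $L^2$ norm $O(|t|\sqrt{m+1})$. Summing over $m$ gives $\langle\Theta\Phi\rangle\ll|t|\sqrt\kappa$, and \eqref{step} follows.

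For \eqref{l2}, expand the square and apply \eqref{l1} to $f(x+y)$ and to $f(x+y)-f(x+y')$. The latter has variance $2v-2C(y-y')$, where $C(z)=2\sum|c_\xi|^2\cos2\pi\xi z$. The mean of $C(y-y')^2$ on $[0,Y]^2$ is
$$
\ll\sum_{\xi,\xi'}|c_\xi c_{\xi'}|^2\min\big(1,(Y|\xi-\xi'|)^{-2}\big)\ll n .
$$
So replacing this variance by $2v$ costs $O(t^2\sqrt n)$.
\end{proof}

\begin{lem}\label{exact}
Let $\Xi$ consist of fractions in $(0,1]$ with denominators at most $Q$, let $c_\xi=c(\xi)$, and let $T\ge8Q^4$. Then $\mathcal E(\lambda,K)\ll K^{-1/14}$.
\end{lem}

\begin{proof}
Only exact solutions of $\xi_1-\xi_2-\xi_3+\xi_4=0$ occur. Write $\xi_j=a_j/q_j$, and note that $q_1q_2\ge K/\lambda$. We may assume $\lambda<4$.

First let $\xi_1=\xi_3$ and $\xi_2=\xi_4$. By \eqref{cbound} the terms with $a_1>\sqrt K$ contribute $O(K^{-1/2})$. In the others $q_2\gg\sqrt K$, and for given $\xi_1,a_2$ the integer $q_2$ lies in an interval of relative length $O(1/K)$. They too contribute $O(K^{-1/2})$.

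In the remaining solutions no two of the four terms cancel. Fix the numerators, let $q_j\asymp N_j$, and put $N=\max N_j\gg\sqrt K$. The largest denominator divides the product of the other three, so it shares a factor $\gg N^{1/3}$ with one of them. Relabel these two as $q_1,q_2$. There are $O(N_1N_2N^{-1/3})$ such pairs. An equation $a/q+a'/q'=h/k\ne0$ implies $(hq-ak)(hq'-a'k)=aa'k^2$, so either pair of denominators determines the other in $O(N^\e)$ ways. The number of solutions is therefore
$$
\ll N^\e\min(N_1N_2N^{-1/3},N_3N_4)\le N^{\e-1/6}(N_1N_2N_3N_4)^{1/2}.
$$
Multiply by $\prod N_j^{-1/2}a_j^{-1}$, and sum over $a_j\ll N$ and over the dyadic ranges.
\end{proof}

In the next proof we describe high frequencies by the singular series and low frequencies by Poisson summation. Chamizo and Iwaniec \cite{CI} made a related division in order to bound $P$.

\begin{lem}\label{clt}
For fixed real $\tau$ we have $\E\,e^{i\tau F/\sqrt L}\to e^{-\sigma^2\tau^2/2}$.
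\end{lem}

\begin{proof}
We may replace $F$ by $F_0(x)=P(x)/(2\pi\sqrt x)=F(x)+O(1)$. Fix a small $\e>0$ and a large integer $B$. With $Z=X^{1/3-\e}$, put
$$
f_1=\sum_{\substack{q\le Z\\0<|a|\le B}}c(\xi)e(\xi x),\qquad
f_2=-\frac1\pi\sum_{\substack{m\le Z\\ \tilde r(m)\le B}}\frac{\tilde r(m)}{\sqrt m}\cos(2\pi\sqrt{mx}).
$$
Let $v_1,v_2$ be their variances as in Lemma~\ref{lind}, the variable for $f_2$ being $\sqrt x$. The multiplicative function $\vartheta_q\prod_{p\mid q}(1-p^{-2})$ has mean $16/(7\zeta(3))$. Hence
$$
\sum_{q\le Z,\ a\ne0}|c(\xi)|^2=\frac1{12}\sum_{q\le Z}\frac{\vartheta_q}q\prod_{p\mid q}(1-p^{-2})\sim2\sigma^2\log Z .
$$
Also $(2\pi^2)^{-1}\sum_{m\le Z}\tilde r(m)^2/m\sim\sigma^2\log Z$. By \eqref{cbound} and \eqref{sing}, the restrictions involving $B$ remove a proportion of these sums that tends to $0$ as $B\to\infty$. For suitable $B$ we thus have $v_1+v_2=(\sigma^2+O(\e))L$.

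Now average with the weight $W(x/X)/X$, where $W\in C_c^\infty(0,\infty)$ is a probability density that is positive on $[1,2]$. For $\xi$ occurring in $f_1$, the mean of $F_0(x)e(-\xi x)$ is $c(\xi)+O(q^{1/2}/X)$. To see this, integrate by parts and apply Poisson summation in $\Z^3$ to each class modulo $q$. The nonzero frequencies are negligible since $q\le X^{1/3}$, and the volume term is negligible since $|\xi|X\ge X^{2/3}$. Poisson summation also gives, as distributions in $R>0$,
$$
P(R^2)=\sum_{m\ge1}r(m)\Big(-\frac{R\cos2\pi R\sqrt m}{\pi m}+\frac{\sin2\pi R\sqrt m}{2\pi^2m^{3/2}}\Big).
$$
For $m\le Z$ and $m'\ne m$ we have $|\sqrt m-\sqrt{m'}|\gg X^{-1/6}$, while $R\asymp X^{1/2}$. The frequencies of $f_1$ are $X^{-2/3}$-separated and of size at least $1/Z$, while the phases in $f_2$ have derivative $O(X^{-1/3})$. Integration by parts therefore removes all off-diagonal terms, and both $F_0(f_1+f_2)$ and $(f_1+f_2)^2$ have mean $v_1+v_2+o(1)$. By \eqref{jarnik} the mean of $F_0^2$ is $\sim\sigma^2L$. Hence
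\begin{equation}\label{bessel}
\E\,|F_0-f_1-f_2|^2\ll\e L .
\end{equation}

Apply Lemma~\ref{lind} to $f_1$ with $T=X^{1-\e}$, $Y=X^{1/3}$, and to $f_2$ with $T=X^{1/2-\e}$, $Y=1$. The frequencies have the form $B!/m$ and $\sqrt m$ respectively, with $m\ll_BZ$ and coefficients $O_B(m^{-1/2})$. In both cases $1/T=o(m^{\alpha-2})$. The geometric mean of the two bounds in Theorem~\ref{t3} shows that we may take $\kappa=o(L)$. For $t=\tau/\sqrt L$ the errors in \eqref{l1} and \eqref{l2} are then $o(1)$, uniformly in $x_0$.

For $0\le y\le X^{1/3}$ we have $\E|f_2(x+y)-f_2(x)|^2\ll y^2Z/X=o(1)$. Averaging over these shifts and using \eqref{l2} gives
$$
\E\,e^{it(f_1+f_2)}=e^{-t^2v_1/2}\,\E\,e^{itf_2}+o(1).
$$
The density of $\sqrt x$ changes by $o(1)$ in $L^1$ on convolution with $w(\cdot/T)/T$, where $T=X^{1/2-\e}$. So \eqref{l1} gives $\E\,e^{itf_2}=e^{-t^2v_2/2}+o(1)$. Use \eqref{bessel} and let $\e\to0$.
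\end{proof}

To reach intervals of bounded length we introduce the scales
$$
J_i=2^i,\qquad Q_i=2^{10J_i},\qquad H_i=2^{9J_i},
$$
and abbreviate $A_{Q_i}$ to $A_i$. Let $I$ be the largest index with $Q_{I+1}\le X^{1/10}$, so that $J_I\asymp L$. After a harmless change of $X$ by $O(X^{1/10})$, we may assume that $H_I\mid X$. For $0\le i\le I$ let $\E_i$ denote conditional expectation on the cells $[kH_i,(k+1)H_i)$. For $i>I$ let $\E_i=\E$. For $i\le I$ the cells of $\E_{i+3}$ have length at least $Q_i^7$. Put
$$
M_i=\E_iF,\qquad m_{i,t}=\E_i\,e^{itA_i}.
$$

\begin{lem}\label{local}
{\rm(a)} There is $c_1>0$ such that for $i\le I$ and $|t|\le1$,
$$
\E_{i+3}|m_{i,t}|\ll e^{-c_1t^2J_i}+|t|J_i^{1/4}+|t|^{3/2}J_i^{1/2}.
$$
{\rm(b)} Let $\delta\le|t|\le1/\delta$, let $k$ be the least index with $H_k\ge3^{Q_i}$, and suppose that $k\le I$. Then
$$
\E_k\,\mathbf 1\{|m_{i,t}|>J_i^{-2}\}\ll_\delta Q_i^{-2}.
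$$
\end{lem}

\begin{proof}
We drop the index $i$.

(a) Put $Y=\sqrt H$, and let $f$ be the part of $A$ with $1/Y\le|\xi|\le1$. The terms $\xi=1/q$ with $q$ odd show that $v\gg J$. By \eqref{cbound}, the increments of $A-f$ over distances at most $Y$ have mean square $O(1)$ on every cell of $\E_{i+3}$. The quantity $m_{i,t}$ changes by $O(Y/H)$ if we first average $e^{itA}$ over shifts in $[0,Y]$. Now apply \eqref{l2}, with $\kappa\ll1$ by Lemma~\ref{exact}.

(b) We may assume that $Q$ is large. The function $A$ has period $\Pi=\operatorname{lcm}(1,\dots,Q)\le3^Q$, and $H\mid\Pi$. Let $x$ be a uniformly chosen multiple of $H$ modulo $\Pi$. It suffices to show that $|m_{i,t}(x)|^{2\nu}$ has mean $O(Q^{-3})$ for some fixed $\nu=\nu(\delta)$. This power is the average over $y_1,\dots,y_{2\nu}\in[0,H]$ of $e^{itW}$, where
$$
W=\sum_{2\le q\le Q,\ |\xi|\le Q}c(\xi)S(\xi)e(\xi x),\qquad S(\xi)=\sum_{j\le2\nu}(-1)^je(\xi y_j).
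$$
For each prime $p\in(Q^{3/4},Q^{4/5}]$ let $W_p$ be the part of $W$ with $p\mid q$. No $q\le Q$ has two such prime factors. Fix $x$ modulo $\Pi/\prod p$. Then the rest of $W$ is constant, and the $W_p$ are independent, real, of mean zero, and $O(Q^{-1/4}\log Q)$. So the conditional mean of $e^{itW}$ has modulus at most $\exp(-\frac14t^2\sum_p\operatorname{Var}W_p)$.

As a function of $x$ modulo $p$, the term $\xi=a/(pm')$ has frequency $a\overline{m'}$. Let $m\le Q^{1/20}$ be odd. The frequency $\overline m$ arises from $\xi=1/(pm)$, and otherwise only from terms with $|a|\ge p/(2m)$. For each $m'\le Q/p$ these $a$ lie in one class modulo $p$. The other terms therefore total $O(Q^{11/20}p^{-2})=O(Q^{-19/20})$. Let $\mathcal Q$ be the set of these products $pm$, and put $R(z)=\sum_{q\in\mathcal Q}e(z/q)/q$. Parseval's identity gives
$$
8\pi^2\sum_p\operatorname{Var}W_p\ge\sum_{q\in\mathcal Q}\frac{|S(1/q)|^2}q-O(1)=\sum_{j,j'}(-1)^{j+j'}R(y_j-y_{j'})-O(1).
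$$
Here $R(0)\gg\log Q$. On any interval of length $H$ the mean of $|R|^2$ is
$$
\ll\sum_{q\in\mathcal Q}\frac1{q^2}+\frac1H\sum_{q\ne q'\in\mathcal Q}\frac1{|q-q'|}\ll Q^{-1/30}.
$$
Join $j\ne j'$ by an edge if $|R(y_j-y_{j'})|>1$. If at least $\nu$ vertices are isolated, the sum over $j,j'$ is at least $\nu R(0)-4\nu^2$, because $R$ is positive definite. Otherwise the graph contains a forest with at least $\nu/2$ edges. On integrating out leaves one at a time, we see that this has probability $O(Q^{-\nu/60})$. The required mean is thus $\ll Q^{-c_2\nu\delta^2}+Q^{-\nu/60}$ with $c_2>0$ absolute, and we take $\nu$ large.
\end{proof}

We must be able to use Lemma~\ref{local} on the rare event that $F$ is near $u$. This is the purpose of the last lemma. Define
$$
\rho(s)=1+\sup_{u\in\R,\ s'\ge s}\frac{\sqrt L}{s'}\,\PP(|F-u|\le s').
$$

\begin{lem}\label{loc}
Let $i\le I$, $\Lambda\ge1$, $s=\Lambda\sqrt{J_i}$ and $\rho=\rho(\sqrt{J_i})$. There is an event $\Omega$ on which
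\begin{equation}\label{omega}
F-M_i\ll s,\qquad F-M_i-(A_i-\E_iA_i)\ll sQ_i^{-1/40},
\end{equation}
and such that for all $u$,
\begin{gather}
\PP\big(\Omega^c,\ \min(|F-u|,|M_i-u|)\le s\big)\ll\frac{\rho\sqrt{J_i}}{\Lambda\sqrt L},\label{bad}\\
\PP(|M_i-u|\le s)\ll\rho s/\sqrt L .\label{conc}
\end{gather}
Moreover, if $0\le\Phi\le1$ and $\E_i\Phi\le\eta\le1$, then
\begin{equation}\label{dec}
\E\big(\Phi\,\mathbf 1\{|F-u|\le\sqrt{J_i}\}\big)\ll\rho\sqrt{\eta J_i/L}.
\end{equation}
\end{lem}

\begin{proof}
Put $U_l=A_{l+1}-A_l$ for $l<I$, and $U_I=F-A_I$. Then
$$
F-M_i=A_i-\E_iA_i+\sum_{i\le l\le I}(U_l-\E_iU_l).
$$
On a cell of $\E_{l+3}$, the increments of $A_{l+1}-A_l$ over distances at most $H_l$ have mean square
$$
\ll\frac1{Q_l}+\sum_{q>Q_l}\sum_{a\ge1}\frac1{qa^2}\min\Big(1,\frac{a^2H_l^2}{q^2}\Big)\ll\frac{H_l}{Q_l}=Q_l^{-1/10}.
$$
With \eqref{incr} for $F-A_{I+1}$, this gives $\E_{l+3}|U_l-\E_jU_l|^2\ll Q_l^{-1/10}$ for $j\le l\le I$. Set
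$$
R_l=|A_l-\E_lA_l|+Q_l^{1/40}\sum_{j\le l}|U_l-\E_jU_l| .
$$
Then
\begin{equation}\label{R}
\E_{l+3}R_l^2\ll J_l,\qquad|F-M_j|\le R_j+\sum_{j\le l\le I}Q_l^{-1/40}R_l .
\end{equation}
Let $\Omega$ be the event that $R_l\le4^{l-i}s$ for $i\le l\le I$. Then \eqref{omega} holds on $\Omega$.

Let $\rho'$ be $1$ plus the supremum of $\sqrt L\,\PP(|M_l-u|\le s')/s'$ over $i\le l\le I$, $u\in\R$ and $s'\ge\sqrt{J_l}$. On the event in \eqref{bad}, choose $l\in[i,I]$ to maximize $4^{-l}R_l$. Then $R_l>4^{l-i}s$, and \eqref{R} gives $F-M_i\ll R_l$. If $l+3\le I$, it also gives $F-M_{l+3}\ll R_l$, so $M_{l+3}-u\ll R_l$. We apply Chebyshev's inequality on each cell of $\E_{l+3}$. The part of the event with this $l$ and with $\lambda<R_l\le2\lambda$, where $\lambda\ge4^{l-i}s$, has probability
$$
\ll\frac{J_l}{\lambda^2}\cdot\frac{\rho'\lambda}{\sqrt L}.
$$
The same bound holds if $l+3>I$, since then $\lambda\ge\sqrt{J_l}\gg\sqrt L$. Summing over dyadic $\lambda$ and over $l$ proves \eqref{bad} with $\rho'$ in place of $\rho$.

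Apply this bound and \eqref{omega} at each level $l\ge i$. We get
$$
\PP(|M_l-u|\le\sqrt{J_l})\ll(\Lambda\rho+\rho'/\Lambda)\sqrt{J_l/L}
$$
for every $\Lambda\ge1$. Thus $\rho'\ll\Lambda\rho+\rho'/\Lambda$, and a large constant $\Lambda$ gives $\rho'\ll\rho$. This proves \eqref{bad} and \eqref{conc}.

For \eqref{dec} take $\Lambda=\eta^{-1/2}$. The contribution of $\Omega^c$ is bounded by \eqref{bad}. That of $\Omega$ is at most $\eta\,\PP(M_i-u\ll s)$, which is bounded by \eqref{conc}.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}

Put $\varphi(t)=\E\,e^{itF}$ and $\tau_0=L^{-0.47}$. For $|t|\le2\tau_0$, Lemma~\ref{local}(a) gives
$$
|\varphi(t)|\le\E|m_{I,t}|+|t|\,\E|U_I-\E_IU_I|\ll e^{-c_1t^2J_I}+L^{-1/5}.
$$
By Lemma~\ref{clt} and dominated convergence,
\begin{equation}\label{centre}
\int_{|t|\le2\tau_0}|\varphi(t)-e^{-\sigma^2Lt^2/2}|\,dt=o(L^{-1/2}).
\end{equation}

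We use test functions $h(z)=\int\gamma(t)e^{itz}dt$ with $\gamma\in C_c^\infty(\R)$. Suppose first that $\gamma$ is supported in $\tau\le|t|\le4\tau$, and that $\gamma^{(j)}\ll\tau^{-j}$ for $j\le2$. Then $h(z)\ll\tau(1+\tau|z|)^{-2}$ and $h'\ll\tau^2$. We claim that, in the notation of Lemma~\ref{loc},
\begin{multline}\label{band}
\E\,h(F-u)\ll\frac\rho{\sqrt L}\Big(\frac1{\tau s}+\frac{\tau\sqrt{J_i}}\Lambda+\frac{\tau^2s^2}{Q_i^{1/40}}\Big)\\
+\tau\sup_{\tau\le|t|\le4\tau}\E\big(|m_{i,t}|\,\mathbf 1\{|F-u|\le2Cs\}\big),
\end{multline}
where $C$ is a large constant.

Let $\mathcal B$ be the event $|M_i-u|\le Cs$. Off $\mathcal B$, either $|F-u|>s$ or the event in \eqref{bad} occurs. These cases give the first two terms. On $\mathcal B$ replace $F$ by $M_i+A_i-\E_iA_i$. By \eqref{omega}--\eqref{conc} the error is covered by the second and third terms. Since $\mathcal B$ is a union of cells of $\E_i$, what remains is at most $\int|\gamma(t)|\,\E(|m_{i,t}|\mathbf 1_{\mathcal B})\,dt$. On $\mathcal B\cap\Omega$ we have $|F-u|\le2Cs$, and $\mathcal B\cap\Omega^c$ is again covered by \eqref{bad}. This proves \eqref{band}.

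Let $\tau_0\le\tau\le1/4$. Take $\Lambda=\tau^{-0.1}$ and the least $i$ with $J_i\ge\tau^{-2.1}$. Then $i+3\le I$ for large $X$, and $s\asymp\tau^{-1.15}$. Lemma~\ref{local}(a) gives $\E_{i+3}|m_{i,t}|\ll\tau^{0.45}$. By \eqref{dec}, applied at level $i+3$ to $O(\Lambda)$ intervals, the last term of \eqref{band} is $\ll\rho\,\tau s\,\tau^{0.225}L^{-1/2}$. Hence
\begin{equation}\label{small}
\E\,h(F-u)\ll\rho(1/\tau)\,\tau^{1/20}L^{-1/2}\qquad(\tau_0\le\tau\le1/4).
\end{equation}

We can now bound $\rho$. Fix $\gamma_1$ supported in $[-1,1]$ whose transform satisfies $h_1\ge\mathbf 1_{[-1,1]}$. For $0<\delta\le1/4$, split $\gamma_1(t/\delta)$ smoothly into a piece on $|t|\le2\tau_0$ and dyadic pieces with $\tau_0\le\tau\le\delta$. Then \eqref{centre} and \eqref{small} give
$$
\rho(1/\delta)\ll1+\delta^{1/20}\rho(1/\delta).
$$
Taking $\delta$ to be a small constant, we conclude that $\rho(1)\ll1$.

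Next let $\tau$ lie in a fixed compact subset of $(0,\infty)$. Fix a large $i$ and take $\Lambda=J_i$, so that $s=J_i^{3/2}$. In the last term of \eqref{band}, the set where $|m_{i,t}|\le J_i^{-2}$ contributes $O((J_iL)^{-1/2})$. For the complementary set use Lemma~\ref{local}(b) and \eqref{dec} at level $k$. Since $J_k\asymp Q_i$, it contributes $O((Q_iL)^{-1/2})$. So $\E\,h(F-u)\ll(J_iL)^{-1/2}$ for large $X$. As $i$ is arbitrary,
\begin{equation}\label{unit}
\E\,h(F-u)=o(L^{-1/2}).
\end{equation}

Finally, let $\gamma\in C_c^\infty(\R)$ be arbitrary and split it as before. The dyadic pieces with $\tau\le\delta$ contribute $O(\delta^{1/20}L^{-1/2})$ by \eqref{small}, and the others $o(L^{-1/2})$ by \eqref{unit}. The central piece is evaluated by \eqref{centre}. Letting $\delta\to0$, and noting that $\int h=2\pi\gamma(0)$, we obtain
$$
\sqrt{2\pi\sigma^2L}\ \E\,h(F-u)=e^{-u^2/(2\sigma^2L)}\int h(z)\,dz+o(1)
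$$
uniformly in $u$. Any continuous function of compact support is a limit of such $h$ in the norm $\sup(1+z^2)|h(z)|$. Since $\rho(1)\ll1$, the formula extends to these functions. It then extends to $\mathbf 1_{(0,\ell]}$ by approximation from above and below. This proves Theorem~\ref{t2}.

The function $P$ decreases on each $[n,n+1)$ and can only jump upwards. Since $\pi$ is transcendental, its one-sided limits at positive integers are nonzero. The changes from positive to negative therefore correspond to the integers $n$ with
$$
0<P(n)<\tfrac{4\pi}3\big((n+1)^{3/2}-n^{3/2}\big),
$$
that is, with $0<F(n)<1+O(1/n)$. By Theorem~\ref{t2} there are $\sim X/\sqrt{2\pi\sigma^2L}$ such $n$ in $[X,2X)$. Changes in the two directions alternate. Summing over dyadic intervals gives $V(X)\sim2X/\sqrt{2\pi\sigma^2L}$, which is Theorem~\ref{t1}. \qed

\section{Lemmas for the proof of Theorem \ref{t3}}

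The notation of this section and the next is independent of the above. Put
$$
\phi(y)=y^\alpha/\alpha,\qquad\Delta(\mathbf y)=\phi(y_1)-\phi(y_2)-\phi(y_3)+\phi(y_4).
$$
Fix a nonnegative $u\in C_c^\infty(0,\infty)$. Fix also an even Schwartz probability density $p$ such that $\tilde p(y)=\int p(v)e^{ivy}dv$ is nonnegative and has compact support. For $a\ge0$ and real $b$, write $N=e^a$, $M=e^b$, $T=NM$, and define
$$
S_v=\frac1{\sqrt N}\sum_nu\Big(\frac nN\Big)\Big(\frac nN\Big)^{iv}e\Big(T\phi\Big(\frac nN\Big)\Big),\qquad
G(a,b)=\int|S_{Kv}|^2p(v)\,dv .
$$
Let $G_0$ be $G$ with its diagonal terms removed. Then $G_0=G-\int u^2+O(1/N)$. The function $G_0$ is real and even in $T$, and
\begin{equation}\label{G0}
G_0(a,b)^2=N^{-2}\sum_{n_1\ne n_2,\ n_3\ne n_4}\omega(\mathbf n/N)\,e\big(T\Delta(\mathbf n/N)\big),
\end{equation}
where
$$
\omega(\mathbf y)=u(y_1)u(y_2)u(y_3)u(y_4)\,\tilde p\Big(K\log\frac{y_1}{y_2}\Big)\tilde p\Big(K\log\frac{y_3}{y_4}\Big)\ge0 .
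$$
Note that $e^{b-a}db=N^{-2}dT$ for fixed $a$. When $K=1$ we let $\mathfrak I=\int\omega\,\delta(\Delta)\,d\mathbf y$ be the singular integral, $\delta$ being the Dirac function.

Define $\beta$ by $1/\alpha+1/\beta=1$, so that $\{\alpha,\beta\}=\{-1,\frac12\}$. Put $u^*(z)=u(y)|\phi''(y)|^{-1/2}$ with $y=z^{\beta-1}$; then $\int u^{*2}=\int u^2$. Let $p^*$ be the density of $(1-\beta)v$ when $v$ has density $p$. A star will mark quantities formed from $(\beta,u^*,p^*)$. Both lemmas below apply to these data as well.

\begin{lem}\label{dual}
Put $A_0=\frac95\log K$. Then for $a\ge0$,
\begin{equation}\label{triv}
\int_{-\infty}^{A_0}G_0(a,b)^2e^{b-a}db\ll K^{-1/5}.
\end{equation}
If $K=1$, the left side is at most $\frac12\mathfrak I+o(1)$ as $a\to\infty$. Moreover, for $a\ge A_0$,
\begin{equation}\label{sym}
\int_{A_0}^\infty|G_0(a,b)^2-G_0^*(b,a)^2|\,e^{-|b-a|}db\ll e^{-a/10}.
\end{equation}
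\end{lem}

\begin{proof}
Put $M_0=K^{9/5}$, $d=n_1-n_2$ and $d'=n_3-n_4$. Majorize the range $|T|\le NM_0$ by a function whose Fourier transform has compact support. By \eqref{G0}, the integral in \eqref{triv} is $\ll M_0N^{-3}$ times the number of $\mathbf n$ with
$$
n_j\asymp N,\qquad0<|d|,|d'|\ll N/K,\qquad\Delta(\mathbf n/N)\ll(NM_0)^{-1}.
$$
These conditions force $d\ll|d'|$. Given $n_2,d,d'$, the function $\Delta(\mathbf n/N)$ is monotone in $n_4$ with derivative of size $\asymp|d'|N^{-2}$. So there are $O(1+N/(M_0|d'|))$ choices for $n_4$. The total is $\ll N^3K^{-2}+N^3(KM_0)^{-1}$, which gives \eqref{triv}.

Let $K=1$ and $0\le T\le N$. Poisson summation and the second derivative test give
$$
S_v=\sqrt N\,I_v(T)+O(1+v^2),\qquad I_v(T)=\int u(y)y^{iv}e(T\phi(y))\,dy .
$$
The function $\mathcal G(T)=\int|I_v(T)|^2p(v)\,dv$ is even and $\int_\R\mathcal G^2=\mathfrak I$. By Minkowski's inequality, $N^{-2}\int_0^NG_0^2\,dT\le\frac12\mathfrak I+o(1)$.

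For \eqref{sym} we use the theorem of Robert and Sargos \cite[Theorem 2]{RS}. It states that the number of $n_j\in(N,2N]$ with $|n_1^\alpha+n_2^\alpha-n_3^\alpha-n_4^\alpha|\le\eta N^\alpha$ is $\ll N^{2+\e}+\eta N^{4+\e}$. Hence the mean of $|S_v|^4$ over $|T|\le T_1$ is $O(N^\e)$ for all $T_1\ge N^2$, uniformly in $v$. It follows that
\begin{equation}\label{rs}
\int_\R G(a,b)^2e^{-|b-a|}db\ll N^\e .
\end{equation}

For $N,M\ge1$, Poisson summation gives
$$
S_v=\sqrt N\sum_{\nu\in\Z}\int u(y)y^{iv}e\big(T(\phi(y)-\nu y/M)\big)\,dy .
$$
Outside a range $\nu\asymp M$, two integrations by parts bound the integral by $O((1+v^2)N^{-2}(M+|\nu|)^{-2})$. For $\nu\asymp M$ the stationary point is $(\nu/M)^{\beta-1}$, and the critical value is $-T(\nu/M)^\beta/\beta$. After a change of variable that makes the phase quadratic, we use
$$
\int f(z)e(-\tfrac12Tz^2)\,dz=\frac{e(-1/8)}{\sqrt T}f(0)+O\big(T^{-3/2}\|f''\|_2^{1/2}\|f'''\|_2^{1/2}\big),
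$$
which follows from Parseval's formula. The result is
$$
|S_v|=|S^*_{(1-\beta)v}|+O\big((1+|v|)^{5/2}N^{-1}M^{-1/2}\big),
$$
where $S^*$ has length $M$ and the same $T$. If $N,M\ge K^{9/5}$, then $K^{5/2}\le N^{8/9}M^{1/2}$. So $G(a,b)^{1/2}-G^*(b,a)^{1/2}\ll N^{-1/9}$, and
$$
G_0(a,b)-G_0^*(b,a)\ll N^{-1/9}\big(1+G(a,b)^{1/2}\big)+1/M .
$$
Now \eqref{sym} follows from \eqref{rs} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lem}\label{equi}
Let $K=1$, and let $\psi\ge0$ be continuous and integrable. Then
$$
\liminf_{N\to\infty}N^{-2}\sum_{\mathbf n\in\Z^4}\omega(\mathbf n/N)\,\psi\big(N^2\Delta(\mathbf n/N)\big)\ge\mathfrak I\int\psi .
$$
\end{lem}

\begin{proof}
We may assume that $\psi$ has compact support. Following Beresnevich and L.~Yang \cite{BY}, we attach a lattice to each ray of the cone $\mathcal C=\{\Delta=0\}$. The rays are spanned by
$$
\mathbf y(\theta)=(1,\theta_1,\theta_2,f(\theta)),\qquad f(\theta)=(\theta_1^\alpha+\theta_2^\alpha-1)^{1/\alpha}.
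$$
Let $U(\theta)\in\mathrm{SL}_4(\R)$ be the map
$$
\mathbf n\mapsto\big(n_1,\ z',\ n_4-f(\theta)n_1-\nabla f(\theta)\cdot z'\big),\qquad z'=(n_2,n_3)-n_1\theta .
$$
Put $D(t)=\operatorname{diag}(e^{-t},1,1,e^t)$, and write $(z_1,z',z_4)=D(\log N)U(\theta)\mathbf n$.

Take a continuous probability density $\chi$ on $\R^2$ with compact support, and insert $1=n_1^2\int\chi(z')\,d\theta$ into the sum. By Taylor's formula the expression in the lemma becomes
$$
\int\sum_{\mathbf z\in D(\log N)U(\theta)\Z^4}\Psi_N(\theta,\mathbf z)\,d\theta .
$$
Here the $\Psi_N\ge0$ have a common compact support and converge uniformly to
$$
\Psi(\theta,\mathbf z)=z_1^2\,\chi(z')\,\omega(z_1\mathbf y(\theta))\,
\psi\Big(\phi'(z_1f(\theta))\Big(z_4-\frac{z'\cdot f''(\theta)z'}{2z_1}\Big)\Big).
$$
We have $\iint\Psi=\mathfrak I\int\psi$. By Siegel's mean value formula and Fatou's lemma, it suffices to show that the lattices $D(t)U(\theta)\Z^4$ equidistribute as $t\to\infty$, when $\theta$ runs over any compact arc of a curve $\theta_2=ce^{\theta_1}$, $c>0$.

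Let $\mathfrak f$ be the flag $\R e_1\subset\{z_4=0\}$, and let $\mathcal P$ be its stabilizer. Then $U(\theta)^{-1}\mathfrak f$ consists of the line through $\mathbf y(\theta)$ and the tangent hyperplane of $\mathcal C$ there. The theorem of P.~Yang \cite[\S1]{Y} gives equidistribution along an analytic arc under two conditions.
\begin{itemize}
\item[(i)] The flags $U(\theta)^{-1}\mathfrak f$ do not all lie in one proper Schubert variety.
\item[(ii)] The $U(\theta)$ do not all lie in one set $\mathcal P\mathsf Hg$, where $g\in\mathrm{SL}_4(\R)$, $\mathsf H$ is a proper algebraic subgroup containing all $D(t)$, and the orbit $\mathsf Hg\Z^4$ is closed with finite invariant measure.
\end{itemize}

Our arcs are transcendental, so an algebraic relation that holds along an arc holds on all of $\mathcal C$. The cone $\mathcal C$ is an open piece of an irreducible cubic if $\alpha=-1$, and of an irreducible quartic if $\alpha=\frac12$. It therefore lies on no hyperplane and no quadric. Its normal vectors fill, up to signs, the cone belonging to $\beta$. So the lines along an arc span $\R^4$, and the hyperplanes have no common nonzero vector. Every proper Schubert variety puts the line in a fixed hyperplane or a fixed vector in the hyperplane. This proves (i).

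Suppose that (ii) fails. We may choose $g$ so that $U(\theta_0)\in\mathcal Pg$ at an interior point $\theta_0$ of the arc. Let $\mathsf H'$ be the identity component of the Zariski closure of the stabilizer of $g\Z^4$ in $\mathsf H$. By Borel's density theorem in the form of Dani \cite{Da}, $\mathsf H'$ contains the $D(t)$ and the unipotent one-parameter subgroups of $\mathsf H$. So $\mathsf H'\mathfrak f$ is open in $\mathsf H\mathfrak f$, and it contains the flags of $g\mathcal C$ along the arc near $\theta_0$.

Consequently, an $\mathsf H'$-invariant subspace of $\mathbb C^4$ that contains $e_1$ is the whole space. Likewise a nonzero invariant subspace cannot lie in $\{z_4=0\}$; being $D(t)$-invariant, it contains $e_4$. The fixed space of the unipotent radical of $\mathsf H'$ is nonzero, invariant, and rational with respect to $g\Z^4$. Hence $\mathsf H'$ acts on it with determinant $1$. As it contains $e_4$, it must contain $e_1$, and so it is $\mathbb C^4$. Thus $\mathsf H'$ is reductive. Two complementary subspaces cannot both contain $e_4$, so $\mathsf H'$ is irreducible.

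The proper connected irreducible subgroups of $\mathrm{SL}_4(\mathbb C)$ are conjugate to $\mathrm{Sp}_4$, $\mathrm{SO}_4$ or $\mathrm{Sym}^3\mathrm{SL}_2$. Each preserves a nondegenerate symmetric or alternating form $\mathsf B$. Invariance under $D(t)$ gives $e_1^\perp=\{z_4=0\}$. Hence the tangent hyperplane of $g\mathcal C$ at $\mathbf y$ is $\mathbf y^\perp$, first along the arc and then everywhere. In particular $\mathsf B(\mathbf y,\mathbf y)=0$ on $g\mathcal C$, so $\mathsf B$ is alternating. Differentiating $\mathsf B(\mathbf y,d\mathbf y)=0$ shows that $\mathsf B$ vanishes on a three-dimensional tangent space. This contradicts nondegeneracy and proves (ii).
\end{proof}

\section{Proof of Theorem \ref{t3}}

Choose $u=1$ on $[e^{-2},16]$, and choose $p$ with $\tilde p>0$ on $[-8,8]$. Let $A\ge0$ and $A+1\le a\le A+2$. Integrate \eqref{G0} against $\max(0,1-|T|e^{-a-A})$, whose Fourier transform is nonnegative. If $c_0$ is small, this gives
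\begin{equation}\label{count}
e^{-2A}\mathcal N(e^A,K)\ll\int_{-\infty}^AG_0(a,b)^2e^{b-a}db .
\end{equation}
For $A\le A_0$ the required bound follows from \eqref{triv}. So let $A>A_0$, and put $\mathcal I=[A_0,A]$.

Define
$$
\mu(s)=\frac1{\pi\cosh s},\qquad k(s)=\mu(s-1)-\mu(s+1).
$$
The function $k$ is odd, it is positive for $s>0$, and $k(s)\sim\frac2\pi(e-e^{-1})e^{-s}$ as $s\to\infty$. Set
$$
J(a)=\int_\R G_0(a,b)^2k(b-a)\,db,\qquad B(a)=\int_{-\infty}^{A_0}G_0(a,b)^2|k(b-a)|\,db .
$$
The substitution $\tau=e^s$ turns $\mu(s)\,ds$ into the Cauchy distribution folded onto $\tau>0$. So \eqref{G0} gives
$$
J(a)=-N^{-2}\sum_{n_1\ne n_2,\ n_3\ne n_4}\omega(\mathbf n/N)\,\psi\big(N^2\Delta(\mathbf n/N)\big),
$$
where $\psi(z)=e^{-2\pi|z|/e}-e^{-2\pi e|z|}\ge0$. In particular $J\le0$, and by \eqref{triv},
\begin{equation}\label{JB1}
J(a)+B(a)\le O(K^{-1/5}).
\end{equation}

When $K=1$ we can say more. The terms with $n_1=n_2$ or $n_3=n_4$ have $\Delta=0$ or $N^2|\Delta|\gg N$, so they may be restored at a cost of $o(1)$. Since $\int\psi=(e-e^{-1})/\pi$, Lemmas \ref{equi} and \ref{dual} give $-J(a)\ge\mathfrak I\int\psi-o(1)$ and $B(a)\le\mathfrak I\int\psi+o(1)$. Thus
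\begin{equation}\label{JB2}
J(a)+B(a)\le o(1)\qquad(K=1,\ a\to\infty).
\end{equation}
Both \eqref{JB1} and \eqref{JB2} hold for $J^*+B^*$ as well.

Now write $\int_{\mathcal I}(J+J^*)$ as a sum of two double integrals. Since $k$ is odd, their parts over $\mathcal I\times\mathcal I$ combine to give
$$
\iint_{\mathcal I\times\mathcal I}\big(G_0(a,b)^2-G_0^*(b,a)^2\big)k(b-a)\,db\,da\ll e^{-A_0/10}\le K^{-1/6},
$$
by \eqref{sym}. The parts where the inner variable is less than $A_0$ total $-\int_{\mathcal I}(B+B^*)$. The parts where it exceeds $A$ are nonnegative. Keeping only the starred one, we obtain
\begin{multline*}
\mathcal D:=\int_{\mathcal I}\int_A^\infty G_0^*(b,a)^2k(a-b)\,da\,db\\
\le\int_{\mathcal I}(J+B+J^*+B^*)+O(K^{-1/6}).
\end{multline*}
By \eqref{JB1} we have $\mathcal D\ll K^{-1/6}(1+A)$. By \eqref{JB2} we have $\mathcal D=o(A)$ when $K=1$.

It remains to average \eqref{count} over $a\in[A+1,A+2]$. We use \eqref{triv} for $b<A_0$ and \eqref{sym} for $b\in\mathcal I$. In the latter range $a-b\ge1$, so $e^{b-a}\ll k(a-b)$. Therefore
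$$
e^{-2A}\mathcal N(e^A,K)\ll\mathcal D+K^{-1/6},
$$
and both assertions of Theorem~\ref{t3} follow. \qed

\end{document}
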